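# Leray and Peano existence theorems for backward stochastic equations on the Brownian filtration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the backward stochastic Navier–Stokes equation in dimension two or three has a global Leray–Hopf solution, adapted to the given Brownian filtration, for every square-integrable terminal value. The nonlinear forcing need only be continuous and satisfy growth bounds. The proof rests on a selection theorem that replaces the missing compactness in $\omega$. The same theorem gives two results in finite dimensions. Every multidimensional BSDE with a continuous generator of linear growth and square-integrable data has an adapted solution. Quadratic systems with Bensoussan–Frehse structure and the usual a priori boundedness condition are solvable for every bounded terminal value. No Markov assumption is made.

## 1. Results

Let $W$ be an $m$-dimensional Brownian motion on $[0,T]$ and $(\mathcal F_t)$ its augmented natural filtration. All processes are progressively measurable for this filtration, and the probability space is never enlarged. Write $E_t=E[\,\cdot\mid\mathcal F_t]$ and $\mu=P\otimes dt$. Throughout, $g\ge0$ is a process in $L^1(\mu)$ and $K\ge0$ is a constant.

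### 1.1. The Navier–Stokes equation

Let $d\in\{2,3\}$ and $\nu>0$. We work in either of two settings.

* **Periodic.** $H$ and $V$ are the mean-zero divergence-free fields in $L^2$ and $H^1$ of a flat $d$-torus. The $\mathbb R^d$-valued processes $\sigma^1,\dots,\sigma^m$ do not depend on $x$. For some $\nu'<\nu$ they satisfy $\sum_l(\sigma^l_t\cdot\zeta)^2\le2\nu'|\zeta|^2$ for all $\zeta\in\mathbb R^d$.
* **No-slip.** $H$ and $V$ are the closures in $L^2$ and $H^1$ of the divergence-free test fields on a bounded open subset of $\mathbb R^d$, and $\sigma=0$.

Let $\|\cdot\|$ be the norm of $H$ or $H^m$, let $A$ be the Stokes operator, and put $\|v\|_V=\|\nabla v\|$. Define the $V'$-valued maps $B(v)=(v\cdot\nabla)v$ and $J_tz=\sum_l(\sigma^l_t\cdot\nabla)z^l$. The equation of Qiu, Tang and You [QTY] is
$$u_t=\xi+\int_t^T\{-\nu Au_s+B(u_s)+J_sZ_s+f(s,u_s,Z_s)\}\,ds-\int_t^TZ_s\,dW_s. \tag{1}$$

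Put $\mathcal E(v,z)=\|v\|_V^2+\|z\|^2$. By the condition on $\sigma$ we can fix $\delta>0$ such that
$$Q_t(v,z):=2\nu\|v\|_V^2-2\langle J_tz,v\rangle+\|z\|^2\ \ge\ 2\delta\,\mathcal E(v,z). \tag{2}$$
The forcing $f:\Omega\times[0,T]\times V\times H^m\to H$ satisfies the following.

* **(F1)** For each $\psi\in H$, $\langle f(t,v,z),\psi\rangle$ is progressively measurable, and is continuous in $(v,z)\in V\times H^m$.
* **(F2)** $2\langle f(t,v,z),v\rangle\le g_t+K\|v\|^2+\delta\,\mathcal E(v,z)$.
* **(F3)** $\|f(t,v,z)\|^2\le\rho(\|v\|)\,(g_t+\mathcal E(v,z))$ for a nondecreasing function $\rho$.

**Theorem A.** *Assume (F1)–(F3) and let $\xi\in L^2(\mathcal F_T;H)$.*

*(i) There is a pair $(u,Z)$ such that $u$ has weakly continuous paths in $H$,*
$$E\Big[\sup_t\|u_t\|^2+\int_0^T\mathcal E(u_s,Z_s)\,ds\Big]<\infty,$$
*and almost surely (1) holds in $V'$ for all $t$. For $t'=T$ and for almost every $t'<T$, the energy inequality*
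$$\|u_t\|^2+E_t\int_t^{t'}\big\{Q_s(u_s,Z_s)-2\langle f(s,u_s,Z_s),u_s\rangle\big\}\,ds\le E_t\|u_{t'}\|^2 \tag{3}$$
*holds for every $t\le t'$.*

*(ii) If $d=2$, then $u$ is continuous in $H$ and (3) is an equality for all $t\le t'$.*

*(iii) Let $d=2$ in the periodic setting, and let $\xi\in L^2(\mathcal F_T;V)$. Suppose that $\rho$ is bounded, or that $\|\xi\|^2+\int_0^Tg\,ds$ is bounded. Then the solution can be chosen strong: $u$ is continuous in $V$ and*
$$E\Big[\sup_t\|u_t\|_V^2+\int_0^T(\|Au_s\|^2+\|Z_s\|_V^2)\,ds\Big]<\infty .$$

### 1.2. Finite-dimensional systems

A *generator* is a map $f:\Omega\times[0,T]\times\mathbb R^k\times\mathbb R^{k\times m}\to\mathbb R^k$ that is progressively measurable and is continuous in $(y,z)$. Consider
$$Y_t=\xi+\int_t^Tf(s,Y_s,Z_s)\,ds-\int_t^TZ_s\,dW_s. \tag{4}$$

**Theorem B.** *Let $f$ be a generator with the following properties.*

* **(P1)** *$2y\cdot f(t,y,z)\le g_t+K|y|^2+(1-\delta)|z|^2$ for some $\delta\in(0,1]$.*
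* **(P2)** *For all $r,\varepsilon>0$ there is $h\in L^1(\mu)$ such that $|f(t,y,z)|\le h_t+\varepsilon|z|^2$ whenever $|y|\le r$.*

*Then for every $\xi\in L^2(\mathcal F_T;\mathbb R^k)$, equation (4) has a solution with $Y$ continuous and $E[\sup_t|Y_t|^2+\int_0^T|Z|^2ds]<\infty$.*

In particular, Theorem B covers every generator with $|f|\le g_t^{1/2}+K(|y|+|z|)$.

Write $z^i$ for the $i$th row of $z$.

**Theorem C.** *Let $f$ be a generator with the following properties.*

* **(Q1)** *For each $r$ there are a constant $C_r$ and a nondecreasing function $\kappa_r$, with $\kappa_r(x)=o(x^2)$ as $x\to\infty$, such that for $|y|\le r$ and all $i$,*
$$|f^i(t,y,z)|\le C_r\Big(|z^i||z|+\sum_{j<i}|z^j|^2\Big)+\kappa_r(|z|).$$
* **(Q2)** *There is a finite set $\mathcal A$ positively spanning $\mathbb R^k$ such that $a\cdot f(t,y,z)\le K(1+|y|+|a^\top z||z|)$ for all $a\in\mathcal A$.*

*Then for every $\xi\in L^\infty(\mathcal F_T;\mathbb R^k)$, equation (4) has a solution with $Y$ bounded and continuous and $\int Z\,dW$ a BMO martingale.*

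### 1.3. Previous results and what is new

**Navier–Stokes.** Qiu, Tang and You [QTY] proved existence and uniqueness on the two-dimensional torus, for $\xi\in L^\infty(\Omega;V)$ and locally monotone forcing. Liu and Zhu [LZ] developed an abstract version. In dimension three they treat a *tamed* equation, and note that no result was known for the true one. To my knowledge, Theorem A is the first global existence theorem for (1) with general random data in dimension three, and the first for general square-integrable data in dimension two.

Assumption (A1) of [QTY] implies (F1)–(F3), with "locally bounded" read as "bounded on balls", as in their proofs. Only (F1) needs comment. Suppose $(v_n,z_n)\to(v,z)$, and let $\chi$ be a weak cluster point of $f(v_n,z_n)$. Local monotonicity gives $\langle\chi-f(v-sw,z),sw\rangle\le C_ws^2$ for $w\in V$ and small $s>0$. Hemicontinuity then gives $\chi=f(v,z)$. Thus Theorem A(iii) contains their existence result.

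**Continuous generators.** Pardoux and Peng [PP] solved the Lipschitz case. For continuous generators of linear growth, existence was known for $k=1$ (Lepeltier and San Martín [LS]) and for Markovian systems (Hamadène, Lepeltier and Peng [HLP]; see [HSW] for infinite horizon). Non-Markovian systems required monotonicity, structural assumptions, or control of the modulus of continuity [Ba, Ha, BDHPS]. Otherwise only weak solutions on an enlarged space were available, for generators independent of $z$ or affine in $z$ [BER, BR]. Theorem B removes these restrictions.

**Quadratic systems.** The scalar case is due to Kobylanski [Ko]. Systems appear in Peng's list of open problems [Pe], and they can fail to have solutions [FR]. Building on Bensoussan and Frehse [BF], Xing and Žitković [XZ] proved existence under conditions of the type (Q1)–(Q2) for *Markovian* systems with locally Hölder terminal data. Non-Markovian results have required smallness or more special structure; see for example [Te, HT, JZ, Ja].

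Most recently, Wang [Wa] proved existence for all bounded $\xi$ when $k=2$, $m=1$ and $f^i=z^i(z^1+z^2)-\frac{\alpha_i}2(z^i)^2$, a game left open in [Ja]. That existence result is a special case of Theorem C, with $\mathcal A=\{\pm e_1,\pm e_2\}$.

We make no uniqueness claim. Uniqueness fails in Theorem B already for ODEs, and in Theorem C by [Wa].

### 1.4. The idea

Approximate solutions may oscillate in $\omega$, so they need not have a convergent subsequence. However, a backward equation on $[t,T]$ allows us to choose among its solutions in any $\mathcal F_t$-measurable way, and then to continue backwards. As with random subsequences [KS], this removes the oscillation at time $t$.

The difficulty is that a choice made at time $t$ destroys whatever was arranged at earlier times, and a dense set of times cannot be listed in decreasing order. We show that the choices can nevertheless be made consistently along *every* countable well-founded tree. Separability of $\mathcal F_T$ then yields a convergent sequence.

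## 2. The selection theorem

Let $\mathbb D_l=\{iT2^{-l}:0\le i\le2^l\}$ and $\mathbb D=\bigcup_l\mathbb D_l$. In this section $H$ is any separable Hilbert space with a fixed orthonormal basis.

A *backward system* consists of nonempty sets $\mathcal S_n(t)$, for $n\ge0$ and $t\in\mathbb D$, of continuous adapted $H$-valued processes on $[t,T]$, with the following properties.

* **(S1)** $\mathcal S_{n+1}(t)\subset\mathcal S_n(t)$.
* **(S2)** If $s\le t$, each element of $\mathcal S_n(t)$ is the restriction of an element of $\mathcal S_n(s)$.
* **(S3)** If $Y^i\in\mathcal S_n(t)$ and $(\Omega_i)$ is a countable $\mathcal F_t$-measurable partition, then $\sum_i1_{\Omega_i}Y^i\in\mathcal S_n(t)$.
* **(S4)** There are finite random variables $M_t$ such that $\|Y_t\|^2\le M_t$ a.s. for each $Y\in\mathcal S_0(t)$.

**Theorem 2.1.** *For every backward system there are $Y^n\in\mathcal S_n(0)$ such that $\langle Y^n_t,v\rangle$ converges in probability for every $t\in\mathbb D$ and every basis vector $v$.*

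A *tree* $\mathcal T$ is a nonempty set of finite sequences of natural numbers that is closed under taking initial segments. Write $|a|$ for the length of $a$, and $a\wedge b$ for the longest common initial segment of $a$ and $b$. A *child* of $a$ is an extension of $a$ in $\mathcal T$ of length $|a|+1$.

The tree is *well-founded* if it has no infinite branch. In that case we may use induction and recursion from children to parents, and the classical notion of ordinal rank [Ke, §2.E].

For $p\in\mathcal T$, let $\mathcal T_p$ be the set of nodes extending $p$, including $p$ itself. A *morphism* is a map $\phi:\mathcal T_p\to\mathcal T_p$ such that
$$|\phi(a)\wedge\phi(b)|\ge|a\wedge b|\qquad\text{for all }a,b\in\mathcal T_p.$$
In particular $|\phi(a)|\ge|a|$. Morphisms need not be injective, and they are closed under composition.

**Lemma 2.2.** *Let $\mathcal T$ be well-founded. Let $(\chi_a)_{a\in\mathcal T_p}$ be $\mathcal F_t$-measurable integer-valued "colours", of which a.s. only finitely many occur. Then there is an $\mathcal F_t$-measurable random morphism $\phi$ such that $a\mapsto\chi_{\phi(a)}$ is a.s. constant.*

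*Proof.* For $S\subset\mathcal T_p$, define countable ordinals by
$$r_S(a)=0\quad(a\notin S),\qquad r_S(a)=\Big(\sup_{b\text{ child of }a}r_S(b)\Big)+1\quad(a\in S),$$
with $\sup\emptyset=0$. Put $r=r_{\mathcal T_p}$.

Fix $\omega$ for which finitely many colours occur. Let $S_c$ be the set of $a\in\mathcal T_p$ such that $\mathcal T_a$ contains a node of colour $c$, and put $r_c=r_{S_c}$. Every node lies in some $S_c$, and a node outside $S_c$ has no child in $S_c$. Since suprema commute with finite maxima, induction gives $r=\max_cr_c$. Take the least $c$ with $r_c(p)=r(p)$.

We define, by recursion on length, a map $\psi$ with $\psi(p)=p$ and $r_c(\psi(a))\ge r(a)$. Suppose $\psi(a)$ is defined and $b$ is a child of $a$. The supremum of $r_c$ over the children of $\psi(a)$ is at least $r(b)$. Since $r(b)$ is a successor ordinal, some child $b'$ of $\psi(a)$ has $r_c(b')\ge r(b)$. Let $\psi(b)$ be the first such child in a fixed enumeration of $\mathcal T$.

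The map $\psi$ preserves lengths and extensions, and takes values in $S_c$. Let $\phi(a)$ be the first node of colour $c$ in $\mathcal T_{\psi(a)}$. Both $\phi(a)$ and $\phi(b)$ extend $\psi(a\wedge b)$, so $\phi$ is a morphism.

Each $r_c(a)$ takes values in the countable set of ordinals at most $r(p)$. It is $\mathcal F_t$-measurable by induction, because $\{\sup_br_c(b)\le\alpha\}=\bigcap_b\{r_c(b)\le\alpha\}$. Hence all the choices above are measurable. On the exceptional null set, take $\phi$ to be the identity. ∎

*Proof of Theorem 2.1.* Let $(t_j,v_j)_{j\ge0}$ list every pair consisting of a time in $\mathbb D$ and a basis vector, each pair infinitely often. For a process $Y$ defined at $t_j$, put
$$c_j(Y)=\lfloor2^j\langle Y_{t_j},v_j\rangle\rfloor .$$

**Step 1: coherent families on well-founded trees.** Fix a well-founded tree $\mathcal T$. We use three definitions.

* A *family over $p$ at time $t$* is a collection $Y^a\in\mathcal S_{|a|}(t)$, indexed by $a\in\mathcal T_p$.
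* It is *$j$-coherent* if $t_j\ge t$ and $c_j(Y^a)=c_j(Y^b)$ a.s. whenever $|a\wedge b|\ge j$.
* A family $(\tilde Y^a)$ at time $s\le t$ *refines* $(Y^a)$ if, for some random morphism $\phi$, a.s. $\tilde Y^a=Y^{\phi(a)}$ on $[t,T]$ for all $a$.

Refinement is transitive. It also preserves $j$-coherence, because morphisms do not shorten common initial segments and there are only countably many pairs of nodes.

*Claim.* Let $s\le t$ be in $\mathbb D$. Every family over $p$ at time $t$ has a refinement at time $s$ that is $j$-coherent for all $j\ge|p|$ with $t_j\in[s,t]$.

We prove this by induction on $p$, for all $s,t$ at once. Assume it holds for the children of $p$. Apply it separately on each subtree $\mathcal T_b$, where $b$ is a child of $p$, and extend $Y^p$ by (S2). The resulting morphisms, together with $p\mapsto p$, form a morphism of $\mathcal T_p$. Two nodes with a common initial segment longer than $p$ lie in the same $\mathcal T_b$. We have therefore shown:

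$(*)$ The claim holds for $p$ with "$j>|p|$" in place of "$j\ge|p|$".

Now let $j=|p|$. If $t_j\notin[s,t]$, we are done. Otherwise we make three successive refinements.

1. Apply $(*)$ on $[t_j,t]$. This gives a family $(\hat Y^a)$ at time $t_j$.
2. The colours $c_j(\hat Y^a)$ are $\mathcal F_{t_j}$-measurable, and by (S4) a.s. only finitely many occur. Take $\phi$ from Lemma 2.2 and replace $\hat Y^a$ by $\sum_b1_{\{\phi(a)=b\}}\hat Y^b$. Since $|\phi(a)|\ge|a|$, this process lies in $\mathcal S_{|a|}(t_j)$ by (S1) and (S3). The new family is a $j$-coherent refinement.
3. Apply $(*)$ on $[s,t_j]$.

Each refinement preserves the coherence already obtained, so the claim follows.

Take $p=\emptyset$, $s=0$, $t=T$, and any family at time $T$. We conclude that every well-founded tree carries processes $Y^a\in\mathcal S_{|a|}(0)$ with
$$c_j(Y^a)=c_j(Y^b)\ \text{ a.s. whenever }|a\wedge b|\ge j. \tag{5}$$

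**Step 2: an infinite branch.** The $\sigma$-field $\mathcal F_T$ is countably generated up to null sets. So there is a sequence $(\gamma_i)$ that is dense among the integer-valued $\mathcal F_T$-measurable variables for the distance $P(\gamma\ne\gamma')$.

Let $\mathcal U$ consist of the empty sequence and of all $(i_0,\dots,i_n)$ that have a *witness*, meaning a process $Y\in\mathcal S_n(0)$ with
$$P(c_j(Y)\ne\gamma_{i_j})\le2^{-j}\qquad(0\le j\le n).$$
By (S1), $\mathcal U$ is a tree.

Suppose $\mathcal U$ is well-founded, and take $(Y^a)_{a\in\mathcal U}$ satisfying (5). Start with $a_0=\emptyset$. Given $a_n=(i_0,\dots,i_{n-1})\in\mathcal U$, choose $i_n$ with $P(c_n(Y^{a_n})\ne\gamma_{i_n})\le2^{-n}$, and put $a_{n+1}=(i_0,\dots,i_n)$. By (5), $c_j(Y^{a_n})=c_j(Y^{a_j})$ for all $j\le n$. Hence $Y^{a_n}$ is a witness for $a_{n+1}$, and $a_{n+1}\in\mathcal U$. This constructs an infinite branch, a contradiction.

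So $\mathcal U$ has an infinite branch $(i_j)$. Let $Y^n$ be a witness for $(i_0,\dots,i_n)$. For $n,n'\ge j$,
$$P\big(|\langle Y^n_{t_j}-Y^{n'}_{t_j},v_j\rangle|>2^{-j}\big)\le2^{1-j}.$$
Every pair $(t,v)$ occurs for arbitrarily large $j$, so $\langle Y^n_t,v\rangle$ is Cauchy in probability. ∎

## 3. Three auxiliary lemmas

The first lemma is the standard BSDE energy estimate.

**Lemma 3.1.** *Let $X$ be a continuous Hilbert-space-valued process on $[t,T]$ with*
$$d\|X\|^2=\mathcal D\,ds+2\langle X,Z\,dW\rangle,\qquad\mathcal D\ge\delta e-K\|X\|^2-\gamma .$$
*Assume $e\ge\|Z\|^2$, $0\le\gamma\in L^1(\mu)$, and $E[\sup\|X\|^2+\int_t^Te\,ds]<\infty$. Put $\Xi=\|X_T\|^2+\int_t^T\gamma\,ds$. Then*
$$\|X_s\|^2\le e^{KT}E_s\Xi,\qquad E_t\Big[\sup_{[t,T]}\|X\|^2+\int_t^Te\,ds\Big]\le C(\delta,K,T)\,E_t\Xi .$$

*Proof.* Integrating $d(\exp(Kr)\|X_r\|^2)$ gives
$$\|X_s\|^2+\delta\int_s^Te_r\,dr\le\exp(KT)\,\Xi-2\int_s^T\exp(Kr)\langle X_r,Z_r\,dW_r\rangle .$$
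The stochastic integral is a martingale. Conditioning gives the first bound and the bound on $E_t\int e$. By the Burkholder–Davis–Gundy inequality, the supremum of the last term has conditional expectation at most $\frac12E_t\sup\|X\|^2+CE_t\int_t^T\|Z\|^2dr$. This gives the rest. ∎

**Lemma 3.2.** *For each generator $f$ and each $n\ge0$, there is a bounded generator, uniformly Lipschitz in $(y,z)$, of the form $f_n=\theta_n\,(f+r_n)$, where*
$$|r_n|\le\frac1{n+1},\qquad\theta_n=1_{\Gamma_n}\min\{1,(n+1-|(y,z)|)^+\}.$$
*Here $\Gamma_n$ is a progressive set with $\mu(\Gamma_n^c)\le2^{-n}$.*

*Proof.* Let $f^\varepsilon$ be the mollification of $f$ in $(y,z)$ at scale $\varepsilon\le1$. Let $\Gamma_n$ be the set of $(\omega,t)$ for which $|f|\le L$ on the ball of radius $n+2$ and $|f^\varepsilon-f|\le1/(n+1)$ on the ball of radius $n+1$. By continuity, $\mu(\Gamma_n^c)\le2^{-n}$ if $L$ is large and $\varepsilon$ is small. Set $f_n=\theta_nf^\varepsilon$ and $r_n=(f^\varepsilon-f)1_{\{\theta_n>0\}}$. ∎

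Note that $\theta_n|y\cdot r_n|\le1$. By the Borel–Cantelli lemma, almost every $(\omega,t)$ lies in all but finitely many $\Gamma_n$. For such points, $f_n\to f$ locally uniformly.

For $\xi\in L^2$, define a continuous martingale and stopping times by
$$M_t=e^{KT}E_t\Big[\|\xi\|^2+\int_0^T(g_s+2)\,ds\Big],\qquad\tau_R=\inf\{t:M_t\ge R\}\wedge T\quad(R>M_0).$$
Then $M\le R$ on $[0,\tau_R]$, and $P(\tau_R<T)\le M_0/R$.

**Lemma 3.3.** *Let $dY^n=-F^n\,dt+Z^n\,dW$ in a finite-dimensional space, with $|Y^n|^2\le M$ and $Z^n\in L^2(\mu)$. Assume that $Y^n_t$ converges in probability for each $t\in\mathbb D$. Assume also that $(F^n1_{[0,\tau_R]})_n$ is uniformly $\mu$-integrable for each $R$.*

*Then $Y^n$ converges uniformly in probability to a continuous process $Y$, and $Z^n$ converges in measure to a process $Z$. If moreover $F^n\to F$ in measure along a subsequence, then $dY=-F\,dt+Z\,dW$.*

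*Proof.* Put $\Delta=Y^n-Y^{n'}$ and $\vartheta=\inf\{t:|\Delta_t|\ge\varepsilon\}\wedge T$. Let $\bar\vartheta$ be the first point of $\mathbb D_l$ with $\bar\vartheta\ge\vartheta$. Optional sampling between $\vartheta\wedge\tau_R$ and $\bar\vartheta\wedge\tau_R$ gives
$$
\begin{aligned}
\varepsilon P\big(\sup|\Delta|\ge\varepsilon,\ \tau_R=T\big)&\le E|\Delta_{\vartheta\wedge\tau_R}|\\
&\le E\Big[2\sqrt R\wedge\max_{\mathbb D_l}|\Delta|\Big]+2\sqrt R\,P(\tau_R<T)+E\int_{\vartheta\wedge\tau_R}^{\bar\vartheta\wedge\tau_R}|F^n-F^{n'}|\,dt .
\end{aligned}
$$
The last integral is over a set of $\mu$-measure at most $T2^{-l}$. Let $n,n'\to\infty$, then $l\to\infty$, then $R\to\infty$. This shows that $Y^n$ is uniformly Cauchy in probability.

Next, Itô's formula gives
$$E\int_0^{\tau_R}|Z^n-Z^{n'}|^2dt\le E|\Delta_{\tau_R}|^2+2E\int_0^{\tau_R}|\Delta|\,|F^n-F^{n'}|\,dt .$$
The right side tends to zero, by uniform integrability and the bound $|\Delta|\le2\sqrt R$. So $Z^n$ converges in $L^2$ on each $[0,\tau_R]$. The last assertion follows on $[0,\tau_R]$ from Vitali's theorem, and on $[0,T]$ by letting $R\to\infty$. ∎

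Finally, an *index of level $n$* is a process $N$ with bounded paths and values in $\{n,n+1,\dots\}$. The bound may depend on $\omega$. Such indices are stable under concatenation in time and under the pasting in (S3).

## 4. Proof of Theorem B

Take $f_n$ from Lemma 3.2. Let $\mathcal S_n(t)$ be the set of continuous processes $Y$ on $[t,T]$ for which there are a process $Z$ and an index $N$ of level $n$ such that
$$Y_s=\xi+\int_s^Tf_{N_r}(r,Y_r,Z_r)\,dr-\int_s^TZ_r\,dW_r,\qquad E\Big[\sup_{[t,T]}|Y|^2+\int_t^T|Z|^2dr\Big]<\infty. \tag{6}$$

Every $f_n$ satisfies (P1) with $g+2$ in place of $g$. Lemma 3.1 therefore gives
$$|Y_s|^2\le M_s,\qquad E_t\Big[\sup_{[t,T]}|Y|^2+\int_t^T|Z|^2dr\Big]\le CM_t. \tag{7}$$

We check that these sets form a backward system. Property (S1) is clear, and (S4) is part of (7). For (S2), solve the Lipschitz BSDE on $[s,t]$ with generator $f_n$ and terminal value $Y_t$, using [PP]. Since $\mathcal S_n(T)=\{\xi\}$, this also shows that all the sets are nonempty. For (S3), paste $Y$, $Z$ and $N$ along the partition. The equation is preserved because the partition is $\mathcal F_t$-measurable. Integrability is preserved by the conditional bound in (7).

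Take $Y^n$ from Theorem 2.1, with associated $Z^n$ and $N^n$, and put $F^n=f_{N^n}(\cdot,Y^n,Z^n)$. By (P2), for all $R$ and $\varepsilon$ there is $h\in L^1(\mu)$ such that
$$|F^n|\le1+h+\varepsilon|Z^n|^2\quad\text{on }[0,\tau_R].$$
Since $Z^n$ is bounded in $L^2(\mu)$, the family $F^n1_{[0,\tau_R]}$ is uniformly integrable.

By Lemma 3.3, along a subsequence, $Y^n\to Y$ uniformly a.s. and $Z^n\to Z$ a.e. Since $N^n\ge n$, we get $F^n\to f(\cdot,Y,Z)$ a.e. Lemma 3.3 now gives (4). Fatou's lemma and (7) give the integrability. ∎

## 5. Proof of Theorem A

We use the Itô formula of Krylov and Rozovskii [KR]. Suppose that $dX=\Psi\,ds+Z\,dW$ in $V'$, with initial value in $H$, and that a.s. $X$, $\Psi$, $Z$ are square-integrable in time with values in $V$, $V'$, $H^m$ respectively. Then $X$ is continuous in $H$, and
$$d\|X\|^2=(2\langle\Psi,X\rangle+\|Z\|^2)\,ds+2\langle X,Z\,dW\rangle .$$

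The form $b(v,w,\psi)=\int(v\cdot\nabla)w\cdot\psi\,dx$ on $V^3$ is antisymmetric in $(w,\psi)$. Hölder's inequality with exponents $6,2,3$, together with $V\subset L^6$, gives
$$|b(v,w,\psi)|\le C\|v\|_V\|w\|_V\|\psi\|^{1/2}\|\psi\|_V^{1/2}. \tag{8}$$

Let $\Pi_n$ be the spectral projection of $A$ onto the eigenvalues below $4^n$, and put $\Delta_j=\Pi_{j+1}-\Pi_j$. These projections have finite rank. In both settings they commute with $A$ and $J_t$.

### Step 1. The backward system

Apply Lemma 3.2, with index $n$, to the generator $\Pi_n(B+f)$ on $\Pi_nH\times(\Pi_nH)^m$, and evaluate the result at $(\Pi_nv,\Pi_nz)$. This gives a bounded Lipschitz map on $H\times H^m$,
$$F_n(t,v,z)=\theta_n\big(\Pi_n[B(\Pi_nv)+f(t,\Pi_nv,\Pi_nz)]+r_n\big)\in\Pi_nH .$$
By antisymmetry and (F2),
$$2\langle F_n(t,v,z),v\rangle\le g_t+2+K\|v\|^2+\delta\,\mathcal E(v,z). \tag{9}$$

Let $\mathcal S_n(t)$ be the set of continuous $H$-valued processes $u$ on $[t,T]$ for which there are a process $Z$ and an index $N$ of level $n$ such that
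$$-du=\{-\nu Au+JZ+F_N(s,u,Z)\}\,ds-Z\,dW,\qquad u_T=\xi,$$
and $E[\sup\|u\|^2+\int_t^T\mathcal E(u,Z)\,ds]<\infty$. By (2), (9) and Lemma 3.1,
$$\|u_s\|^2\le M_s,\qquad E_t\Big[\sup_{[t,T]}\|u\|^2+\int_t^T\mathcal E(u,Z)\,ds\Big]\le CM_t. \tag{10}$$
Properties (S1), (S3) and (S4) follow as in Section 4.

For (S2), take $N=n$ on $[s,t]$. The equation then decouples. The component $\Pi_nu$ solves a finite-dimensional Lipschitz BSDE, and each $\Delta_ju$ with $j\ge n$ solves a finite-dimensional linear one. All of these are solvable by [PP]. By (2) and Lemma 3.1 on $[s,t]$,
$$E\Big[\sup_{[s,t]}\|\Delta_ju\|^2+\int_s^t\mathcal E(\Delta_ju,\Delta_jZ)\,dr\Big]\le C\,E\|\Delta_ju_t\|^2\qquad(j\ge n), \tag{11}$$
with $C$ independent of $j$. Summing over $j$ gives the required extension.

Take $u^n\in\mathcal S_n(0)$ from Theorem 2.1, using an eigenbasis of $A$. Let $Z^n$ and $N^n$ be the associated processes, and put $F^n=F_{N^n}(\cdot,u^n,Z^n)$.

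### Step 2. Low frequencies

Antisymmetry and (8) give $\|\Pi_iB(v)\|\le C_i\|v\|^{1/2}\|v\|_V^{3/2}$. Hence, by (F3), the drift of $\Pi_iu^n$ on $[0,\tau_R]$ is bounded in norm by
$$C_{i,R}\big(1+g^{1/2}+\|Z^n\|+\|u^n\|_V^{3/2}\big).$$
By (10), this is bounded in $L^{4/3}(\mu)$ uniformly in $n$. Lemma 3.3 shows that, for each $i$, $\Pi_iu^n$ converges uniformly in probability and $\Pi_iZ^n$ converges in measure.

### Step 3. High frequencies

Since $f$ is nonlinear in $(\nabla u,Z)$, we need strong convergence, and in dimension three no energy equality is available for the limit. Instead we test each frequency block with a convex function of bounded gradient, in the spirit of [BM].

For $\psi\in\Delta_jH$ we have $2^j\|\psi\|\le\|\psi\|_V\le2^{j+1}\|\psi\|$. So (8) gives $\|\Delta_jB(v)\|\le C2^{j/2}\|v\|_V^2$. With (F3) and (10),
$$E\int_0^{\tau_R}\|\Delta_jF^n\|\,ds\le C_R2^{j/2}. \tag{12}$$

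Fix $n$, $j$ and $\varepsilon>0$. Put $w=\Delta_ju^n$, $z=\Delta_jZ^n$ and $\varphi=(\varepsilon^2+\|w\|^2)^{1/2}$. The finite-dimensional Itô formula gives
$$d\varphi=\Big(\frac q{2\varphi}-\frac{\langle\Delta_jF^n,w\rangle}\varphi\Big)ds+\frac{\langle w,z\,dW\rangle}\varphi,\qquad q=Q(w,z)-\varphi^{-2}\sum_l\langle w,z^l\rangle^2 .$$

Split each $z^l$ into its components parallel and orthogonal to $w$, and write $z=z_\parallel+z_\perp$, with $z_\parallel=0$ if $w=0$. Since $\langle(\sigma^l\cdot\nabla)w,w\rangle=0$, we have $\langle Jz_\parallel,w\rangle=0$. Therefore
$$q=Q(w,z_\perp)+\varepsilon^2\varphi^{-2}\|z_\parallel\|^2\ge0 .$$
On $\{\|w\|\le\varepsilon\}$, this and (2) give $q/(2\varphi)\ge c\,\varepsilon^{-1}\mathcal E(w,z)$, where $c>0$ depends only on $\delta$. Also $\varphi_{\tau_R}-\varphi_0\le\|w_{\tau_R}\|\le\sqrt R$. Taking expectations and using (12), we obtain
$$E\int_0^{\tau_R}1_{\{\|w\|\le\varepsilon\}}\mathcal E(w,z)\,ds\le C_R\,\varepsilon\,2^{j/2}.$$

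Choose $\varepsilon=L2^{-j}$, so that $\|u^n\|_V\le L$ implies $\|w\|\le\varepsilon$. Put $\mathcal E_i^n=\mathcal E((I-\Pi_i)u^n,(I-\Pi_i)Z^n)$. Summing over $j\ge i$ gives
$$E\int_0^{\tau_R}1_{\{\|u^n\|_V\le L\}}\,\mathcal E_i^n\,ds\le C_RL\,2^{-i/2}.$$
Hence, for every $\eta>0$,
$$\sup_n\mu(\mathcal E^n_i>\eta)\le\frac{TM_0}R+\frac C{L^2}+\frac{C_RL\,2^{-i/2}}\eta .$$
Let $i\to\infty$, and then $R,L\to\infty$. The tails tend to zero in measure, uniformly in $n$. Together with Step 2, this shows that $(u^n,Z^n)$ is Cauchy in measure in $V\times H^m$.

### Step 4. Passage to the limit

Pass to a subsequence along which $(u^n,Z^n)\to(u,Z)$ a.e. in $V\times H^m$, and each $\Pi_iu^n$ converges uniformly a.s. Since $\|u^n_t\|^2\le M_t$, we may take $u_t$ to be the weak limit of $u^n_t$ for every $t$. Then $u$ is adapted and weakly continuous. Fatou's lemma and (10) give the stated integrability.

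Since $N^n\ge n$, at almost every $(\omega,t)$ the cutoff $\theta_{N^n}$ eventually equals $1$, and $(\Pi_{N^n}u^n,\Pi_{N^n}Z^n)\to(u,Z)$ in $V\times H^m$. By (8) and (F1), almost everywhere
$$\Pi_iF^n\to\Pi_i[B(u)+f(\cdot,u,Z)],\qquad\langle F^n,u^n\rangle\to\langle f(\cdot,u,Z),u\rangle .$$
Lemma 3.3 gives the projection of (1) by each $\Pi_i$. The drift in (1) lies a.s. in $L^1(0,T;V')$, so (1) holds in $V'$.

For the energy inequality, put $\mathcal D^n=Q(u^n,Z^n)-2\langle F^n,u^n\rangle$. For $\Lambda\in\mathcal F_t$, Itô's formula gives
$$E\,1_\Lambda\Big[\|u^n_t\|^2+\int_t^{t'}\mathcal D^n\,ds\Big]=E\,1_\Lambda\|u^n_{t'}\|^2 .$$
The processes $\mathcal D^n$ converge a.e. to the integrand in (3). They are bounded below by $-(g+2+KM)\in L^1(\mu)$. For $t'=T$ and for almost every $t'$, the right side converges to $E\,1_\Lambda\|u_{t'}\|^2$ by dominated convergence. Weak lower semicontinuity and Fatou's lemma give (3). This proves (i).

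### Step 5. Dimension two

For $d=2$, Ladyzhenskaya's inequality gives $\|B(v)\|_{V'}\le C\|v\|\|v\|_V$. So the drift in (1) lies a.s. in $L^2(0,T;V')$, and Itô's formula gives (ii).

Under the hypotheses of (iii), $\rho(\|u\|)$ is bounded by a single constant for all approximate solutions, by (10). Add to the definition of $\mathcal S_n(t)$ the requirements that $u$ be continuous in $V$ and that $EX<\infty$, where
$$X=\sup_{[t,T]}\|u\|_V^2+\int_t^T(\|Au\|^2+\|Z\|_V^2)\,ds .$$
Property (S2) still holds: multiply (11) by $4^j$ before summing.

On the two-dimensional torus, $\langle B(v),Av\rangle=0$ for $v\in D(A)$ [Tm, Lemma 3.1]. Hence
$$2\langle F_N(s,u,Z),Au\rangle\le\delta\|Au\|^2+C(1+g+\mathcal E(u,Z)).$$
Since $A^{1/2}$ commutes with $J$, we can apply (2) and Lemma 3.1 to $(A^{1/2}u,A^{1/2}Z)$. With (10), this yields
$$E_tX\le C(E_t\|\xi\|_V^2+M_t).$$
So (S3) also holds, and Steps 2–4 apply to the smaller system. The bound passes to the limit by Fatou's lemma.

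Finally, $\|B(u)\|\le C\|u\|_V\|Au\|$, so the drift in (1) lies a.s. in $L^2(0,T;H)$. Itô's formula for $A^{1/2}u$ gives continuity in $V$. ∎

## 6. Proof of Theorem C

We use the Lyapunov function of Bensoussan and Frehse [BF], as in [XZ], and include the computation. Write $D^2h[z,z]=\sum_{i,j}\partial_{ij}h\;z^i\cdot z^j$.

**Lemma 6.1.** *Let $R,C_0>0$, and let $\kappa$ be nondecreasing with $\kappa(x)=o(x^2)$. There are a constant $C$ and a smooth function $h$, with $h(0)=0$ and $h>0$ elsewhere, such that*
$$\tfrac12D^2h(y)[z,z]-Dh(y)\cdot x\ge|z|^2-C$$
*whenever $|y|\le2R$ and $|x^i|\le C_0(|z^i||z|+\sum_{j<i}|z^j|^2)+\kappa(|z|)$ for all $i$.*

*Proof.* For positive constants $\alpha_i$, set
$$U_{k+1}=0,\qquad U_i=\exp(\cosh(\alpha_iy_i)+U_{i+1}),\qquad h=U_1-U_1(0).$$
Put $\pi_i=U_1\cdots U_i$, $\eta_{k+1}=0$, and $\eta_i=\alpha_i\sinh(\alpha_iy_i)z^i+U_{i+1}\eta_{i+1}$. Differentiation gives
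$$\partial_ih=\pi_i\alpha_i\sinh(\alpha_iy_i),\qquad D^2h[z,z]=\sum_i\pi_i\big(|\eta_i|^2+\alpha_i^2\cosh(\alpha_iy_i)|z^i|^2\big).$$
Since $\partial_ih\,z^i=\pi_i\eta_i-\pi_{i+1}\eta_{i+1}$,
$$C_0|z|\sum_i|\partial_ih||z^i|\le2C_0|z|\sum_i\pi_i|\eta_i|\le\sum_i\pi_i\big(\tfrac12|\eta_i|^2+2C_0^2|z|^2\big).$$
So the left side of the desired inequality is at least
$$\sum_j\pi_j|z^j|^2\Big[\frac{\alpha_j^2}2-2C_0^2\sum_i\frac{\pi_i}{\pi_j}-C_0\sum_{i>j}\frac{|\partial_ih|}{\pi_j}\Big]-\kappa(|z|)\sum_i|\partial_ih| .$$

For $i\le j$ we have $\pi_i/\pi_j\le1$. For $i>j$ and $|y|\le2R$, the ratios in the bracket are bounded in terms of $R$ and $\alpha_{j+1},\dots,\alpha_k$ only. Choose $\alpha_k,\dots,\alpha_1$ in this order so that every bracket is at least $2$. Since $\pi_j\ge1$ and $\kappa$ is subquadratic, the result follows. ∎

### Step 1. The backward system

Put $\ell(y)=\max_{a\in\mathcal A}a\cdot y$. Since $\mathcal A$ positively spans $\mathbb R^k$, we have $\ell(y)\ge c|y|$ for some $c>0$. By (Q2), the approximations of Lemma 3.2 satisfy
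$$a\cdot f_n(t,y,z)\le C_1(1+\ell(y))+K(n+1)|a^\top z|\qquad(a\in\mathcal A),$$
with $C_1$ independent of $n$. Define $\mathcal S_n(t)$ by (6), with the additional requirement
$$1+\ell(Y_s)\le\|1+\ell(\xi)\|_\infty\,e^{C_1(T-s)}. \tag{13}$$
All these processes satisfy $|Y|\le R$ for a fixed constant $R$. Properties (S1) and (S4) are clear.

For (S2), extend $Y$ to $[s,t]$ using the generator $f_n$. The extension is bounded, because $f_n$ and $Y_t$ are. For each $a\in\mathcal A$, a Girsanov transformation with bounded kernel removes the term $K(n+1)|a^\top Z|$. Under the resulting equivalent measure,
$$a\cdot Y_r+C_1\int_s^r(1+\ell(Y_{r'}))\,dr'$$
is a submartingale on $[s,t]$. Thus $\beta(r)=\|1+\ell(Y_r)\|_\infty$ satisfies $\beta(r)\le\beta(t)+C_1\int_r^t\beta$. Gronwall's lemma gives (13) on $[s,t]$.

Since $|f_n^i|\le|f^i|+1$, condition (Q1) and Lemma 6.1 provide one function $h$ that works for all $f_n$. Let $Y\in\mathcal S_0(t)$, let $t\le\vartheta\le\vartheta'\le T$ be stopping times, and let $p$ be $\mathcal F_\vartheta$-measurable with $|p|\le R$. Itô's formula gives
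$$h(Y_\vartheta-p)+E_\vartheta\int_\vartheta^{\vartheta'}|Z|^2ds\le E_\vartheta\big[h(Y_{\vartheta'}-p)+C_2(\vartheta'-\vartheta)\big]. \tag{14}$$
In particular $E_\vartheta\int_\vartheta^T|Z|^2ds\le C_3$ for a fixed constant $C_3$. This conditional bound gives (S3), as before.

Theorem 2.1 now provides $Y^n\in\mathcal S_n(0)$ such that $Y^n_t\to\bar Y_t$ in probability for each $t\in\mathbb D$. Let $Z^n$ and $F^n$ be as in Section 4. The drifts $F^n$ are not yet known to be uniformly integrable, so we use (14) in place of Lemma 3.3.

### Step 2. The limit is continuous

By (14) and bounded convergence, $h(\bar Y_t-p)+C_2t$ is a bounded submartingale indexed by $\mathbb D$, for each deterministic $p$ with $|p|\le R$. Almost surely these submartingales have one-sided limits along $\mathbb D$ at every time. This holds simultaneously for all rational $p$, and hence for all $p$ by uniform continuity of $h$.

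If $y$ and $y'$ are two cluster points of $\bar Y$ from the same side at the same time, then $h(y-p)=h(y'-p)$ for all $|p|\le R$. Taking $p=y$ gives $y'=y$. So $\bar Y$ itself has one-sided limits.

Define $Y_t=\bar Y_{t+}$ for $t<T$, and $Y_T=\xi$. Then $Y$ is càdlàg and adapted, and $h(Y_t-p)+C_2t$ is a bounded submartingale. Martingales in the Brownian filtration are continuous, so by the Doob–Meyer decomposition this submartingale has no downward jumps. Thus, almost surely,
$$h(Y_{t-}-p)\le h(Y_t-p)\qquad\text{for all }t\in(0,T]\text{ and all }|p|\le R .$$
Taking $p=Y_t$ shows that $Y$ is continuous.

For $t\in\mathbb D$ with $t<T$, the submartingale property also gives $h(\bar Y_t-p)\le E_th(Y_t-p)=h(Y_t-p)$ for all such $p$. Hence $\bar Y_t=Y_t$.

### Step 3. Uniform convergence and conclusion

Let $\vartheta=\inf\{t:|Y^n_t-Y_t|\ge\varepsilon\}\wedge T$, and let $\bar\vartheta$ be the first point of $\mathbb D_l$ with $\bar\vartheta\ge\vartheta$. Apply (14) to $Y^n$ on $[\vartheta,\bar\vartheta]$ with $p=Y_\vartheta$. Since $h(y)\le C|y|$ for $|y|\le2R$,
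$$Eh(Y^n_\vartheta-Y_\vartheta)\le C\,E\Big[\max_{\mathbb D_l}|Y^n-Y|+\sup_{|s-s'|\le T2^{-l}}|Y_s-Y_{s'}|+2^{-l}\Big].$$
Let $n\to\infty$ and then $l\to\infty$. Since $h$ is bounded away from zero on $\{\varepsilon\le|y|\le2R\}$, we obtain $\sup_t|Y^n_t-Y_t|\to0$ in probability. By boundedness, the convergence also holds in $L^2$.

The conditional bound from (14) gives
$$E\Big(\int_0^T|Z^n|^2ds\Big)^2=2E\int_0^T|Z^n_s|^2\,E_s\Big[\int_s^T|Z^n_r|^2dr\Big]ds\le2C_3^2 .$$
Also $|F^n|\le C(1+|Z^n|^2)$. By Itô's formula and the Cauchy–Schwarz inequality,
$$E\int_0^T|Z^n-Z^{n'}|^2ds\le2E\Big[\sup_t|Y^n_t-Y^{n'}_t|\int_0^T(|F^n|+|F^{n'}|)\,ds\Big]\longrightarrow0 .$$

So $Z^n\to Z$ in $L^2(\mu)$. Consequently $(F^n)$ is uniformly integrable and converges in measure to $f(\cdot,Y,Z)$. Passing to the limit gives (4). The bound $E_\vartheta\int_\vartheta^T|Z|^2ds\le C_3$ also passes to the limit, and this is the BMO property. ∎
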